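\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage[title]{appendix}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Pb{\mathbb P}
\newcommand\Dcal{\mathcal D}
\newcommand\Gcal{\mathcal G}
\newcommand\Pcal{\mathcal P}
\newcommand\Rcal{\mathcal R}
\newcommand\Tcal{\mathcal T}
\newcommand\Om{\Omega}
\newcommand\al{\alpha}
\newcommand\si{\sigma}
\newcommand\na{\nabla}
\newcommand\pa{\partial}
\newcommand\Tm{T_{\max}}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\id{id}
\renewcommand\Re{\operatorname{Re}}
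\renewcommand\Im{\operatorname{Im}}

\title{Generic finite-time singularity formation\\ for the Euler equations in a tetrahedron,\\ with and without noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a typical smooth flow of an ideal fluid blows up in finite time when the container is a tetrahedron with no obtuse dihedral angles. The Euler equations are locally wellposed there in $C^{1,\al}$, and the data that generate global solutions lie in finitely many subspaces of codimension at least two. Noise does not restore regularity: there is an open and dense set of smooth data which blow up almost surely under every smooth finite-dimensional transport or additive noise. Both results rest on the fact that the velocity gradient at a vertex solves a closed equation.
\end{abstract}

\section{Introduction}

An ideal incompressible fluid filling a container $\Om\subset\R^3$ obeys the Euler equations,
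\begin{subequations}\label{E.euler}
\begin{align}
\pa_tu+(u\cdot\na)u+\na p=0\quad&\text{in}\quad\Om,\\
\Div u=0\quad&\text{in}\quad\Om,\\
u\cdot n=0\quad&\text{on}\quad\pa\Om.
\end{align}
\end{subequations}
Here $u$ is the velocity, $p$ is the pressure and $n$ is the outer unit normal.

It is now known that regular solutions can break down. Elgindi and Jeong proved this in certain domains with corners~\cite{EJ19,EJ21}, Elgindi for $C^{1,\al}$ velocities on~$\R^3$~\cite{El21}, and Chen and Hou for smooth data in a cylinder~\cite{CH}. Singularities from smooth data without boundaries were obtained in 2026 by OpenAI~\cite{OAI}, by Zheng~\cite{Zh26} and by Alp\"oge, Buckmaster and Coiculescu~\cite{ABC}.

These theorems raise the question of whether blowup is the rule or the exception. In the multiscale constructions the datum is adjusted at every scale. The stability results in~\cite{EGM,CH} concern perturbations of a particular profile within a symmetry class, and Vasseur and Vishik have shown that singular solutions are linearly unstable~\cite{VV}. To our knowledge, there is no domain in which it has been decided whether a typical smooth datum blows up.

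A related question is whether singularities survive random perturbations of the equation, such as
\begin{equation}\label{E.sto}
du+\big[(u\cdot\na)u+\na p\big]\,dt+\sum_{k=1}^N\big[(\xi_k\cdot\na)u+\na q_k-f_k\big]\circ dW^k=0 .
\end{equation}
The $W^k$ are independent Brownian motions, the differentials are of Stratonovich type, $\xi_k$ and~$f_k$ are smooth divergence-free fields tangent to the boundary, and $u$ satisfies the same constraints as in~\eqref{E.euler}. Transport noise regularizes linear transport equations~\cite{FGP} and delays blowup for the Navier--Stokes equations~\cite{FL,Zhao}. For the Euler equations, blowup is prevented by suitable superlinear It\^o noise~\cite{BMX}, and with high probability by strong linear multiplicative noise~\cite{GV}. With transport or additive noise there is a local theory~\cite{GV,CFH}, but we are not aware of any result that decides whether such noise can prevent singularities.

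We answer both questions when $\Om$ is a tetrahedron whose dihedral angles are at most~$\frac\pi2$, which we call \emph{non-obtuse}. Examples are the regular tetrahedron and all nearby ones. No symmetry of the container or of the flow is assumed. The first result reads informally as follows; see Theorems~\ref{T.lwp} and~\ref{T.gen2} for precise statements.

\begin{theorem}\label{T.gen}
In a non-obtuse tetrahedron, the Euler equations~\eqref{E.euler} are locally wellposed in $C^{1,\al}(\overline\Om)$ for small $\al>0$. Every datum outside a finite union of closed subspaces of codimension at least two blows up at a finite time $\Tm$, with
\[
\int_0^{\Tm}\|\curl u(t)\|_{L^\infty}\,dt=\infty .
\]
In particular, blowup occurs for an open and dense set of $C^\infty$ data.
\end{theorem}

The second result, made precise in Theorem~\ref{T.sto2}, shows that no noise of the form~\eqref{E.sto} changes this picture, however strong it is.

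\begin{theorem}\label{T.sto}
In a non-obtuse tetrahedron there is an open and dense set of smooth data for which the solution to~\eqref{E.sto} blows up almost surely, whatever the fields $\xi_k,f_k$ are. For a generic choice of the $f_k$, every datum blows up almost surely, and $\Pb(\Tm>t)\le Ce^{-ct}$ with constants that do not depend on the datum.
\end{theorem}

Our starting point is the idea behind the blowup theorem of C\'ordoba, Enciso and Grubic for water waves with an angled crest~\cite{CEG}. They observed that an acute corner supports no harmonic functions of low degree. The pressure near the tip is therefore determined locally to second order, and the velocity gradient at the tip solves an ODE. When that ODE blows up, so must the flow. We use this principle at a vertex~$a$ of the container, where it forces the Hessian of the pressure to be a multiple of the identity. Consequently $A:=\na u(a)$ satisfies
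\begin{equation}\label{E.RE}
\frac{dA}{dt}+A^2=\frac13(\tr A^2)\,I .
\end{equation}
This is the restricted Euler model of Vieillefosse~\cite{Vi} and Cantwell~\cite{Ca}, which is usually derived by discarding the nonlocal part of the pressure. At a vertex it holds exactly, for flows of finite energy. Moreover, $A$ is determined by one complex number~$z$, in terms of which \eqref{E.sto} reduces to
\begin{equation}\label{E.SDE}
dz=\bar z^2\,dt+\sum_{k=1}^N\big(b_k+\bar c_k\bar z\big)\circ dW^k
\end{equation}
with constants $b_k,c_k\in\C$. Without noise, all orbits blow up except for those on three rays.

The closest earlier work is that of Elgindi and Jeong~\cite{EJ21} on the cone $\{0<x_3<x_2<x_1\}$. They used the octahedral reflection group to prove local wellposedness in H\"older spaces, derived a closed ODE for the vorticity at the vertex, and deduced blowup from smooth, compactly supported data. For that cone, the deterministic vertex mechanism is due to them. We add three things: an elliptic theory for arbitrary non-obtuse angles, where there is no reflection group; the resulting genericity theorem in bounded containers; and almost sure blowup in the presence of noise. For the local theory we follow Ebin and Marsden~\cite{EM}, whose method was adapted to stochastic forcing in~\cite{MMS}. Deducing blowup from a controllability property of the noise is an idea that de Bouard and Debussche used for the Schr\"odinger equation~\cite{dBD}.

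Let us also say what we do not prove. Both questions remain open in smooth domains and on~$\R^3$. The restriction on the angles reflects the fact that harmonic functions with Neumann conditions are generally not $C^2$ at an obtuse edge. As in~\cite{CEG}, we bound the lifespan without locating the first singularity, which may form away from the vertices. Finally, the noise in~\eqref{E.sto} advects the velocity; the circulation-preserving noise of~\cite{CFH} is not covered.

The paper is organized as follows. Section~\ref{S.prelim} describes tangent fields near a vertex and introduces the Lagrangian formulation. In Section~\ref{S.apriori} we derive~\eqref{E.SDE} and the a priori estimate. Local existence is proved in Section~\ref{S.lwp}, and Theorems~\ref{T.gen} and~\ref{T.sto} in Section~\ref{S.sing}. The elliptic estimates used along the way are established in Section~\ref{S.ell}. Appendix~\ref{A.aux} contains a lemma on smooth dependence, and Appendix~\ref{A.ODE} the analysis of~\eqref{E.SDE}.

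\section{Preliminaries}\label{S.prelim}

\subsection{Definitions and notation}

Throughout, $\Om$ is an open non-obtuse tetrahedron with barycentric coordinates $\ell_0,\dots,\ell_3$. The face $F_i$ is the subset of $\overline\Om$ where $\ell_i=0$, and $n_i$ is its outer unit normal. We say that a vertex is \emph{active} if at most one of the three dihedral angles that meet there is a right angle, and we denote by $m$ the number of active vertices. If all the angles are acute, $m=4$.

In any case $m\ge2$. Indeed, join two faces when their normals are not orthogonal. The resulting graph is connected. Otherwise the relation $\sum_i\na\ell_i=0$ would split into two orthogonal parts, both zero, whereas any three normals are linearly independent. Removing a leaf of a spanning tree leaves a connected graph on three faces, and these meet at an active vertex. A spanning tree has at least two leaves.

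We fix $\al\in(0,\beta)$, where $\beta=\beta(\Om)$ is given by Proposition~\ref{P.ell}. The norms of $C^\al(\overline\Om)$ and $C^{1,\al}(\overline\Om)$ are written $\|\cdot\|_\al$ and $\|\cdot\|_{1,\al}$, and
\[
E:=\{v\in C^{1,\al}(\overline\Om,\R^3): v\cdot n_i=0\text{ on }F_i\text{ for all }i\},\qquad E_\si:=\{v\in E:\Div v=0\}.
\]
The fields $\xi_k,f_k$ belong to $E_\si\cap C^\infty(\overline\Om)$, and we extend them to compactly supported smooth fields on~$\R^3$. The deterministic equations correspond to $N=0$. We set $(\na v)_{ij}:=\pa_jv_i$. The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on $\Om$ and~$\al$.

\subsection{Tangent fields at a vertex}

Let $a$ be a vertex, and label the faces that contain it as $F_1,F_2,F_3$. Any $v\in E$ vanishes at~$a$. Differentiating $v\cdot n_j=0$ along $F_j$, we see that $A:=\na v(a)$ satisfies
\begin{equation}\label{E.diag}
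A^\top n_j=\lambda_jn_j,\qquad j=1,2,3,
\end{equation}
for some real numbers $\lambda_j$. The matrices with this property form a commutative algebra. With $\zeta:=e^{2\pi i/3}$, we define on it the linear map
\[
z(A):=-\frac13\sum_{j=1}^3\zeta^{-j}\lambda_j,\qquad\text{so that}\qquad \lambda_j=\frac13\tr A-2\Re\big(\zeta^jz(A)\big),
\]
and we write $z_a(v):=z(\na v(a))$. Note that $z(A)=0$ exactly when $A$ is a multiple of the identity, and that $\Im z(A)^3\ne0$ exactly when the $\lambda_j$ are distinct. Multiplying out the formula for $\lambda_j$ gives
\begin{equation}\label{E.prod}
z(AA')=-\overline{z(A)}\;\overline{z(A')}\qquad\text{if }\tr A=\tr A'=0 .
\end{equation}

\begin{lemma}\label{L.vertex}
If $a$ is active and $v\in E$, then $\curl v(a)=0$ if and only if $z_a(v)=0$.
\end{lemma}

\begin{proof}
If $A$ is symmetric, \eqref{E.diag} yields $(\lambda_i-\lambda_j)\,n_i\cdot n_j=0$. At least two of the three products $n_i\cdot n_j$ with $i<j$ are nonzero, so all the $\lambda_j$ coincide. The converse is obvious.
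\end{proof}

\begin{lemma}\label{L.onto}
The values of $z_a(v)$ at the four vertices can be prescribed arbitrarily with a polynomial field $v\in E_\si$ of degree at most three.
\end{lemma}

\begin{proof}
The field $v:=\na(\ell_0^2\ell_1\ell_2)\times\na\ell_3$ is divergence-free and tangent to every face. At the vertex where $\ell_0=1$ we have $(\lambda_1,\lambda_2,\lambda_3)=(d,-d,0)$, with $d:=\det(\na\ell_1,\na\ell_2,\na\ell_3)\neq0$. At the other vertices $\ell_0^2\ell_1\ell_2$ vanishes at least to third order, so $\na v=0$ there. Permuting the indices and taking linear combinations proves the claim.
\end{proof}

\subsection{The Lagrangian formulation}

Let $\Dcal$ be the set of maps $X\in\id+E$ that are $C^1$ diffeomorphisms of~$\overline\Om$. Such a map sends each face onto itself and fixes the vertices, so composition with $X$ or $X^{-1}$ preserves~$E$.

The set $\Dcal$ is open in the affine space $\id+E$. Indeed, any $w\in E$ satisfies $|w\cdot\na\ell_i|\lesssim\|\na w\|_{L^\infty}\ell_i$. If $\na w$ is small, $\id+w$ is therefore an injective map that sends $\Om$ into $\Om$ and $\pa\Om$ into~$\pa\Om$. The image of $\Om$ is open and closed in~$\Om$, so $\id+w\in\Dcal$. For general $X\in\Dcal$ we write $X+w=(\id+w\circ X^{-1})\circ X$. This also shows that $\Dcal$ contains a ball around $X$ whose radius depends only on $\|(\na X)^{-1}\|_{L^\infty}$.

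Given $v,w\in E$, we set $\Gcal(v,w):=\na q$, where
\begin{equation}\label{E.G}
\Delta q=-\tr(\na v\,\na w)+\frac1{|\Om|}\int_\Om\tr(\na v\,\na w)\,dx,\qquad \pa_nq=0 .
\end{equation}
The Neumann datum is zero because the faces are flat. By Proposition~\ref{P.ell}, $\Gcal(v,w)\in E$ and
\begin{equation}\label{E.tame}
\|\Gcal(v,w)\|_{1,\al}\lesssim\|\tr(\na v\,\na w)\|_\al .
\end{equation}
With $\Gamma_X(V,V'):=\Gcal(V\circ X^{-1},V'\circ X^{-1})\circ X$, the system that we solve on $\Dcal\times E$ is
\begin{equation}\label{E.lag}
\begin{aligned}
dX&=V\,dt+\sum_k\xi_k(X)\circ dW^k,\\
dV&=-\Gamma_X(V,V)\,dt+\sum_k\big[f_k(X)-\Gamma_X(\xi_k(X),V)\big]\circ dW^k,
\end{aligned}
\end{equation}
with $X(0)=\id$ and $V(0)=u_0\in E_\si$. The Eulerian unknowns are recovered as
\[
u:=V\circ X^{-1},\qquad\na p:=\Gcal(u,u),\qquad\na q_k:=\Gcal(\xi_k,u).
\]

\section{The a priori estimates}\label{S.apriori}

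In this section $W$ is a piecewise $C^1$ path, so \eqref{E.lag} is an ODE, and $(X,V)$ is a solution on an interval $[0,T)$.

\subsection{The equation at a vertex}

\begin{lemma}\label{L.ode}
The field $u$ is divergence-free and solves~\eqref{E.sto}. At each active vertex~$a$, the function $z(t):=z_a(u(t))$ solves~\eqref{E.SDE} with $b_k:=z_a(f_k)$ and $c_k:=z_a(\xi_k)$.
\end{lemma}

\begin{proof}
Equation~\eqref{E.sto} follows from the chain rule. Differentiating $(\na u)\circ X=\na V(\na X)^{-1}$ in time, we get
\begin{equation}\label{E.grad}
\frac d{dt}\big[(\na u)\circ X\big]=\Big\{-(\na u)^2-\na^2p+\sum_k\big(\na f_k-\na u\,\na\xi_k-\na^2q_k\big)\dot W^k\Big\}\circ X .
\end{equation}
By~\eqref{E.G}, the trace of the right hand side does not depend on the point. Hence $\Div u(t)$ is constant in space, and it vanishes because $u$ is tangent to the boundary.

Now evaluate~\eqref{E.grad} at~$a$, which is fixed by~$X$, and apply the linear map~$z$. The fields $\na p$ and $\na q_k$ belong to $E$ and are curl-free, so their contribution is zero by Lemma~\ref{L.vertex}. The remaining terms are computed with~\eqref{E.prod}.
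\end{proof}

\subsection{The H\"older estimate}

\begin{lemma}\label{L.bkm}
Let $N=0$. If $T<\infty$ and $\int_0^T\|\curl u\|_{L^\infty}\,dt<\infty$, then $\|u(t)\|_{1,\al}$ is bounded on $[0,T)$.
\end{lemma}

\begin{proof}
Since $u$ vanishes at the vertices, $\|u\|_{1,\al}$ is comparable to $y(t):=\|\na u(t)\|_\al$. By~\eqref{E.tame}, the $C^\al$ norm of the expression in braces in~\eqref{E.grad} is at most $C\|\na u\|_{L^\infty}\,y$. As $\Om$ is convex, the logarithm of the distance between two trajectories changes at a rate of at most $\|\na u\|_{L^\infty}$. Integrating the H\"older quotients of $\na u$ along pairs of trajectories, we obtain
\[
y(t)\le y(0)+C\int_0^t\|\na u\|_{L^\infty}\,y\,ds\le y(0)+C\int_0^t\big[1+\|\curl u\|_{L^\infty}\log(e+y)\big]\,y\,ds ,
\]
where the second inequality is Proposition~\ref{P.ell}(iii). As in~\cite{BKM}, Gronwall's inequality then gives a double exponential bound for~$y$.
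\end{proof}

\section{The local existence theorem}\label{S.lwp}

\subsection{Statement of the result}

When $W$ is a Brownian motion, we understand~\eqref{E.lag} pathwise, as a rough differential equation driven by the Stratonovich lift of $(t,W)$. By the solution to~\eqref{E.sto} we mean the corresponding field $u=V\circ X^{-1}$.

We need the following facts from~\cite[Chapters 3, 8 and 9]{FH}. Suppose that the vector fields of a rough differential equation are bounded, together with three derivatives, on a ball of a Banach space. Then there is a unique solution starting at the center, for a time that depends only on these bounds, the radius and the rough path norm. The solution depends continuously on the datum and on the rough path. The lifts of the dyadic piecewise linear interpolations of $W$ converge almost surely to the Stratonovich lift. In finite dimensions, the pathwise solution agrees almost surely with that of the Stratonovich equation.

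\begin{theorem}\label{T.lwp}
For every $u_0\in E_\si$ and almost every path~$W$, the system~\eqref{E.lag} has a unique maximal solution $(X,V)\in C([0,\Tm),\Dcal\times E)$, with $\Tm>0$. Moreover:
\begin{enumerate}
\item[(i)] $u(t)\in E_\si$, and $z_a(u(t))$ solves~\eqref{E.SDE} on $[0,\Tm)$ for each active vertex~$a$.
\item[(ii)] If $\Tm<\infty$, then $\limsup_{t\to\Tm}\|u(t)\|_{1,\al}=\infty$.
\item[(iii)] If $N=0$, then $u$ is a classical solution to~\eqref{E.euler}, and it is unique among Lipschitz solutions. In this case, $\Tm<\infty$ implies $\int_0^{\Tm}\|\curl u\|_{L^\infty}\,dt=\infty$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{T.lwp}}

We claim that the vector fields in~\eqref{E.lag} are $C^\infty$ on $\Dcal\times E$, and that each of their derivatives is bounded on the sets
\begin{equation}\label{E.sets}
\|X\|_{1,\al}+\|(\na X)^{-1}\|_{L^\infty}+\|V\|_{1,\al}\le M .
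\end{equation}
This is clear for $\xi_k(X)$ and $f_k(X)$, so let us consider~$\Gamma$. For $g\in E$, put
\[
L_Xg:=\big(\Div(g\circ X^{-1}),\,\curl(g\circ X^{-1})\big)\circ X .
\]
The components of $L_Xg$ are linear combinations of entries of $\na g\,(\na X)^{-1}$. Since $C^\al$ is a Banach algebra, $L_X$ depends smoothly on $X$ as an operator $E\to C^\al$. By Proposition~\ref{P.ell}(ii) we have $\|g\|_{1,\al}\le C(M)\|L_Xg\|_\al$ on the set~\eqref{E.sets}. Furthermore,
\[
L_X\,\Gamma_X(V,V')=\Big(-Q+\frac1{|\Om|}\int_\Om Q\det\na X\,dx,\ 0\Big),\qquad Q:=\tr\big[\na V(\na X)^{-1}\na V'(\na X)^{-1}\big],
\]
and the right hand side is a smooth function of $(X,V,V')$ with values in $C^\al$. The claim follows from Lemma~\ref{L.smooth}.

We thus obtain a unique maximal solution, by Picard's theorem if $N=0$ and by the facts recalled above otherwise. If $\Tm<\infty$, it cannot stay in a set of the form~\eqref{E.sets}. On compact subintervals of $[0,\Tm)$ it is the limit of the solutions driven by piecewise linear paths, so (i) follows from Lemma~\ref{L.ode}.

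To prove (ii), suppose that $\Tm<\infty$ and that $\|u\|_{1,\al}$ is bounded. Let $\phi_t$ be the flow of $\sum_k\xi_k\circ dW^k$. It preserves $\overline\Om$, and the spatial derivatives of $\phi_t$ and $\phi_t^{-1}$ are almost surely bounded on $\overline\Om$ over bounded time intervals~\cite{Ku}. The map $\phi_t^{-1}\circ X$ is the flow of the field $(\na\phi_t)^{-1}u\circ\phi_t$, which is bounded in $C^{1,\al}$. Hence $X$ and $V=u\circ X$ remain in a set of the form~\eqref{E.sets}, a contradiction.

Finally, let $N=0$. The difference $w$ between $u$ and a Lipschitz solution satisfies $\frac d{dt}\|w\|_{L^2}^2\le2\|\na u\|_{L^\infty}\|w\|_{L^2}^2$, which gives uniqueness. The last assertion follows from (ii) and Lemma~\ref{L.bkm}.\qed

\section{Finite-time singularity formation}\label{S.sing}

For $z\in\C$, let us define
\begin{equation}\label{E.T}
\Tcal(z):=\frac13\int_0^\infty|z^3+s|^{-4/3}\,ds .
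\end{equation}
This is finite precisely when $z$ lies outside the set
\[
\Rcal:=\{z\in\C:z^3\in(-\infty,0]\},
\]
which consists of three closed rays. We have $z_a(u)\in\Rcal$ when the eigenvalues of $\na u(a)$ are $-s,-s,2s$ for some $s\ge0$. The precise version of Theorem~\ref{T.gen} is the following.

\begin{theorem}\label{T.gen2}
For every $u_0\in E_\si$, the lifespan of the solution to~\eqref{E.euler} satisfies
\begin{equation}\label{E.life}
\Tm\le\min_{a\ \mathrm{active}}\Tcal\big(z_a(u_0)\big).
\end{equation}
In addition:
\begin{enumerate}
\item[(i)] The data with $\Tm=\infty$ are contained in a union of $3^m$ closed subspaces of codimension~$m$. Its complement is open and dense in $E_\si$, in $E_\si\cap C^\infty(\overline\Om)$, and among the polynomial data of degree at most $d$, for each $d\ge3$.
\item[(ii)] If the solution exists for all $t\in\R$, its vorticity vanishes at every active vertex.
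\item[(iii)] If $u_0$ is random and $(z_a(u_0))_{a\ \mathrm{active}}$ has a bounded density on $\C^m$, as is the case for any nondegenerate Gaussian measure, then $\Pb(\Tm>t)\le Ct^{-2m}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{T.lwp}, $z_a(u(t))$ is a solution to $\dot z=\bar z^2$ on $[0,\Tm)$. Lemma~\ref{L.det} then gives~\eqref{E.life}.

If $\Tm=\infty$, each of the $m$ numbers $z_a(u_0)$ must lie on one of the three lines that contain~$\Rcal$. The map $u_0\mapsto(z_a(u_0))_a$ is linear and continuous, and by Lemma~\ref{L.onto} it is onto in each of the spaces listed. This proves~(i).

Reversing time amounts to replacing $u_0$ by $-u_0$, and $\Rcal\cap(-\Rcal)=\{0\}$. So (ii) follows from Lemma~\ref{L.vertex}.

For (iii), extend the integral in~\eqref{E.T} to the whole line to get $\Tcal(z)\le C|\Im z^3|^{-1/3}$. The area of $\{\Tcal>t\}$ is then at most
\[
Ct^{-2}\int_0^{2\pi}|\sin3\varphi|^{-2/3}\,d\varphi=C't^{-2},
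\]
and by~\eqref{E.life} all the $z_a(u_0)$ lie in this set when $\Tm>t$.
\end{proof}

Let us now turn to Theorem~\ref{T.sto}.

\begin{theorem}\label{T.sto2}
Let $\xi_k,f_k\in E_\si\cap C^\infty(\overline\Om)$, $1\le k\le N$, be arbitrary, and let $a$ be an active vertex.
\begin{enumerate}
\item[(i)] If $u_0\in E_\si$ and $\na u_0(a)$ has three distinct eigenvalues, then $\Tm<\infty$ almost surely.
\item[(ii)] If $\curl f_k(a)\ne0$ for some $k$, there are $C,c>0$ such that $\Pb(\Tm>t)\le Ce^{-ct}$ for all $t>0$ and all $u_0\in E_\si$.
\end{enumerate}
In both cases, $\limsup_{t\to\Tm}\|u(t)\|_{1,\al}=\infty$ almost surely.
\end{theorem}

\begin{proof}
By Theorem~\ref{T.lwp}, $\Tm$ does not exceed the explosion time of the solution to~\eqref{E.SDE} that starts at $z_a(u_0)$. The hypothesis of (i) says that $\Im z_a(u_0)^3\ne0$. By Lemma~\ref{L.vertex}, that of (ii) says that some $b_k$ is nonzero. The theorem is therefore a consequence of Proposition~\ref{P.sde} and Theorem~\ref{T.lwp}(ii).
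\end{proof}

By Lemma~\ref{L.onto}, the hypotheses in (i) and (ii) are open and dense conditions on $u_0$ and on $f_k$, respectively.

\begin{remark}
An exceptional set is unavoidable in Theorem~\ref{T.gen2}, since Gavrilov's compactly supported steady flows~\cite{Ga} fit in any container.
\end{remark}

\begin{remark}
The tetrahedron $\{0<x_3<x_2<x_1<\pi\}$ is non-obtuse, and its reflections tile the torus $\R^3/2\pi\mathbb Z^3$. Reflecting as in~\cite{EJ21}, we get from each solution a Lipschitz, piecewise $C^{1,\al}$ periodic flow. Theorem~\ref{T.gen2} shows that blowup is generic in this class of periodic flows. It says nothing about the globally smooth members of the class, whose vorticity vanishes at the vertices.
\end{remark}

\section{The div--curl system on a non-obtuse tetrahedron}\label{S.ell}

\subsection{Statement of the results}

The general theory of elliptic problems on polyhedra can be found in~\cite{Da,MR}. We give a direct proof, by Campanato's method, of the three estimates that we have used.

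\begin{proposition}\label{P.ell}
There is $\beta\in(0,1]$, depending only on $\Om$, such that the following holds for $0<\al<\beta$.
\begin{enumerate}
\item[(i)] If $f\in C^\al(\overline\Om)$ has zero mean, the solution $q\in H^1(\Om)$ to $\Delta q=f$, $\pa_nq=0$ satisfies $\na q\in E$.
\item[(ii)] For all $v\in E$, $\|v\|_{1,\al}\lesssim\|\Div v\|_\al+\|\curl v\|_\al$.
\item[(iii)] For all $v\in E_\si$, $\|\na v\|_{L^\infty}\lesssim1+\|\curl v\|_{L^\infty}\log(e+\|v\|_{1,\al})$.
\end{enumerate}
\end{proposition}

We will use the fact that, on a bounded convex domain $D$, the fields with zero normal trace satisfy
\begin{equation}\label{E.L2}
\|w\|_{L^2(D)}\le C_D\big(\|\Div w\|_{L^2(D)}+\|\curl w\|_{L^2(D)}\big),
\end{equation}
see~\cite[Corollary 3.16]{ABDG}.

\subsection{Estimates on the tangent cones}

For a proper subset $I$ of $\{0,1,2,3\}$, let
\[
K:=\{x\in\R^3:n_i\cdot x<0\text{ for all }i\in I\},\qquad K_s:=K\cap B_s(0).
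\]
Thus $K$ is the whole space, a half-space, a wedge or a trihedral cone. We denote by $\Pcal$ the space of affine vector fields that are tangent to the faces of~$K$. There are finitely many such cones, so the constants below can be chosen independently of~$I$.

\begin{lemma}\label{L.cone}
There is $\beta\in(0,1]$ with the following property. If $h\in H^1(K_1)$ is harmonic and satisfies the Neumann condition on the faces of $K$, there is $P\in\Pcal$ such that
\[
\|\na h-P\|_{L^2(K_s)}\le s^{\frac52+\beta}\|\na h\|_{L^2(K_1)}\qquad\text{for all }0<s<1 .
\]
\end{lemma}

\begin{proof}
Expanding in Neumann eigenfunctions of $\Sigma:=K\cap\mathbb S^2$, we write $h$ as a sum of homogeneous harmonic functions $r^\lambda\varphi$, whose degrees $\lambda\ge0$ form a discrete set. Their gradients are orthogonal on each $K_s$, with norms proportional to $s^{\lambda+1/2}$. It therefore suffices to show that $H:=r^\lambda\varphi$ is a polynomial when $0<\lambda\le2$. We can then take $P$ to be the gradient of the terms of degree at most two, and $\beta$ such that there is no degree in $(2,2+\beta)$.

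By even reflection, $H$ is smooth up to the open faces, and $\pa_n|\na^kH|^2=0$ there for every~$k$. Consider now a corner of $\Sigma$ with angle $\theta$, and let $\rho$ be the geodesic distance to it. If $\theta=\frac\pi2$, two reflections show that $\varphi$ is smooth up to the corner. If $\theta<\frac\pi2$, separation of variables in geodesic polar coordinates gives $\varphi=\varphi_0+\varphi_1$. Here the angular average $\varphi_0$ extends to a smooth rotationally symmetric function, and $\na^j\varphi_1=O(\rho^{\pi/\theta-j})$. In both cases $\na H$ and $\na^2H$ are bounded on $\Sigma$, and $\na^3H=O(\rho^{\epsilon-1})$ for some $\epsilon>0$.

Take $k:=1$ if $\lambda\le1$ and $k:=2$ otherwise, so that $\mu:=\lambda-k\in(-1,0]$. The components of $\na^kH$ are harmonic and homogeneous of degree~$\mu$. Their restrictions $\psi$ to $\Sigma$ therefore solve $-\Delta_\Sigma\psi=\mu(\mu+1)\psi$. We multiply by $\psi$, sum over the components and integrate by parts outside small discs around the corners. The boundary terms vanish on the sides of $\Sigma$, and they are $O(\rho^\epsilon)$ on the small arcs. Hence
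\[
\int_\Sigma|\na_\Sigma\na^kH|^2=\mu(\mu+1)\int_\Sigma|\na^kH|^2 .
\]
If $\mu<0$ this forces $\na^kH=0$, and if $\mu=0$ it forces $\na^kH$ to be constant.
\end{proof}

\begin{lemma}\label{L.step}
Let $v\in L^2(K_1)$ have zero normal trace on the faces of~$K$. Suppose that $g:=(\Div v,\curl v)$ is continuous on $\overline{K_1}$ and that $g(0)=(\Div P_0,\curl P_0)$ for some $P_0\in\Pcal$. Then, for $0<s<1$,
\[
\inf_{P\in\Pcal}\|v-P\|_{L^2(K_s)}\lesssim s^{\frac52+\beta}\inf_{P\in\Pcal}\|v-P\|_{L^2(K_1)}+\osc_{K_1}g .
\]
\end{lemma}

\begin{proof}
Subtracting an element of $\Pcal$ changes neither the hypotheses nor the conclusion. We may thus assume that the infimum on the right, which we call $J$, equals $\|v\|_{L^2(K_1)}$. Integrating $g$ against a fixed function in $C_c^\infty(K_1)$ shows that $|g(0)|\lesssim J+\osc g$. As $\Pcal$ is finite-dimensional, $P_0$ can be chosen with norm at most $C|g(0)|$. After subtracting it, we have
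\[
\|g\|_{L^\infty}\le\osc g,\qquad\|v\|_{L^2(K_1)}\lesssim J+\osc g .
\]

Let $v=\na\phi+w$ be the Helmholtz decomposition on $K_1$. Then $\|w\|_{L^2}\lesssim\osc g$ by~\eqref{E.L2}. Let $\phi_1$ solve $\Delta\phi_1=\Div v$, with Neumann conditions on the faces and Dirichlet conditions on the sphere, so that $\|\na\phi_1\|_{L^2}\lesssim\osc g$. The function $h:=\phi-\phi_1$ satisfies the hypotheses of Lemma~\ref{L.cone}, and $\|v-\na h\|_{L^2(K_1)}\lesssim\osc g$. The estimate follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P.ell}}

Let $v$ be either the field $\na q$ in (i) or an element of~$E$, and put $g:=(\Div v,\curl v)$. Fix $x\in\overline\Om$, and let $d_i$ be the distance from $x$ to the plane $\Pi_i$ of~$F_i$. Choose $r_0>0$ so that no ball of radius $r_0$ meets all four planes. For $r\le r_0$, let $I(r):=\{i:d_i<r\}$ and
\[
e(r):=r^{-5/2}\inf_P\|v-P\|_{L^2(\Om\cap B_r(x))},
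\]
where $P$ ranges over the affine fields tangent to $\Pi_i$ for all $i\in I(r)$. For any $\si\in(0,1)$ we trivially have
\begin{equation}\label{E.trivial}
e(\si r)\le\si^{-5/2}e(r).
\end{equation}

Since any three normals are independent, there is $C_0\geq5$ such that, for each proper subset $I$, some point of $\bigcap_{i\in I}\Pi_i$ lies within distance $C_0\max_{i\in I}d_i$ of~$x$. (If $I$ is empty, we take $x$ itself.) Let $\si\le1/C_0$, and call $r$ \emph{regular} if no $d_i$ belongs to $[\si r/C_0,r)$. In this case $I(\si r)=I(r)=:I$, and there is $x'\in\bigcap_{i\in I}\Pi_i$ with $|x-x'|\le\si r$. Then
\[
B_{\si r}(x)\subset B_{2\si r}(x')\subset B_{r/2}(x')\subset B_r(x),
\]
and $\Om$ coincides with the cone $x'+K$ inside $B_{r/2}(x')$.

The condition on $g$ in Lemma~\ref{L.step} holds at~$x'$. If $v\in E$, we take as $P_0$ the first order Taylor polynomial of $v$ at~$x'$. If $v=\na q$, we take $P_0(y):=\frac13f(x')(y-x')$. Rescaling and using that lemma with $s=4\si$, we find that, for regular~$r$,
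\begin{equation}\label{E.iter}
e(\si r)\le C_1\si^\beta e(r)+C(\si)\osc_{\Om\cap B_r(x)}g ,
\end{equation}
with $C_1$ independent of~$\si$.

Fix $\si$ such that $C_1\si^\beta\le\frac12\si^\al$, and let $r_k:=\si^kr_0$. Each $d_i$ spoils the regularity of at most two of these radii, so at most eight of them are not regular. We use~\eqref{E.trivial} for those and~\eqref{E.iter} for the others. Since $e(r_0)\lesssim\|g\|_{L^\infty}$ by~\eqref{E.L2}, we arrive at the bounds
\begin{equation}\label{E.decay}
e(r_k)\lesssim r_k^\al\|g\|_\al,\qquad e(r_k)\lesssim\|g\|_{L^\infty},
\end{equation}
uniformly in $x$ and~$k$.

Campanato's theorem~\cite{Cam} asserts that $\|v\|_{1,\al}\lesssim M+\|v\|_{L^2}$ if, on every set $\Om\cap B_r(x)$ with $x\in\overline\Om$, the $L^2$ distance from $v$ to the affine fields is at most $Mr^{\frac52+\al}$. The first bound in~\eqref{E.decay} thus proves (i) and~(ii).

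For (iii), let $P_k$ attain the infimum in $e(r_k)$. By the second bound in~\eqref{E.decay} and the equivalence of norms on affine fields,
\begin{gather*}
|\na P_0|+|\na P_{k+1}-\na P_k|\lesssim\|g\|_{L^\infty},\\
|\na v(x)-\na P_k|\lesssim\|g\|_{L^\infty}+r_k^\al\|v\|_{1,\al}.
\end{gather*}
Hence $|\na v(x)|\lesssim(k+1)\|g\|_{L^\infty}+r_k^\al\|v\|_{1,\al}$. It remains to choose the first $k$ for which $r_k^\al\|v\|_{1,\al}\le1$.\qed

\begin{appendices}

\section{An auxiliary lemma}\label{A.aux}

The operator $L_X$ of Section~\ref{S.lwp} is not onto, so the implicit function theorem does not apply to it directly. We use the following substitute.

\begin{lemma}\label{L.smooth}
Let $S,Y,Z$ be Banach spaces. Suppose that the operators $L_s:Y\to Z$ and the vectors $y_s\in Z$ are smooth functions of $s$ on an open subset of~$S$, and that $\|g\|\le C\|L_sg\|$ for all $g\in Y$, with $C$ locally bounded. If $L_sg_s=y_s$ for every $s$, then $s\mapsto g_s$ is smooth. Its derivatives are bounded in terms of $C$ and of the derivatives of $L$ and~$y$.
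\end{lemma}

\begin{proof}
The function $g$ is locally bounded, and
\[
L_s(g_{s+h}-g_s)=y_{s+h}-y_s-(L_{s+h}-L_s)g_{s+h}.
\]
Therefore $g$ is locally Lipschitz, and the right hand side equals $y_s'h-(L_s'h)g_s+o(\|h\|)$. The range of $L_s$ is closed, so it contains the linear term. It follows that $g$ is differentiable and that
\[
L_s(g_s'h)=y_s'h-(L_s'h)g_s .
\]
This is an equation of the original form for the operator $g_s':S\to Y$. The first displayed identity, applied to it, shows that $g'$ is continuous. So far we have only used that $L$ and $y$ are~$C^1$. By induction on $k$, $g$ is $C^k$ whenever $L$ and $y$ are, and the bounds follow by differentiating the equation.
\end{proof}

\section{Blowup for the equation at a vertex}\label{A.ODE}

\subsection{The deterministic equation}

\begin{lemma}\label{L.det}
The maximal forward existence time of the solution to $\dot z=\bar z^2$ with $z(0)=z_0$ is $\Tcal(z_0)$. If $z_0\notin\Rcal$, then $\Re z^3\to+\infty$ as $t\to\Tcal(z_0)$. If $z_0\in\Rcal$, then $z\to0$ as $t\to\infty$.
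\end{lemma}

\begin{proof}
Since $\frac d{dt}z^3=3|z|^4$, we have $z^3=z_0^3+s(t)$, where $s$ is real, $s(0)=0$ and $\dot s=3|z_0^3+s|^{4/3}$. All the assertions follow by separating variables.
\end{proof}

\subsection{The stochastic equation}

Let $\tau$ be the explosion time of~\eqref{E.SDE}, and let $\Pb_z$ denote the law of the solution that starts at~$z$.

\begin{proposition}\label{P.sde}
If some $b_k$ is nonzero, there are $C,c>0$ such that $\Pb_z(\tau>t)\le Ce^{-ct}$ for all $z\in\C$. For arbitrary $b_k$ and $c_k$, we have $\Pb_z(\tau<\infty)=1$ whenever $\Im z^3\ne0$.
\end{proposition}

\begin{proof}
We will use the support theorem of Stroock and Varadhan~\cite{SV} in the following form. Suppose that the $dW^k$ are replaced by $h_k(t)\,dt$, with piecewise constant controls $h_k$, and that the resulting ODE has a solution on $[0,T]$. Then the diffusion stays in any given tube around that solution with positive probability.

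\medskip\noindent\emph{Step 1: Intervals on which the noise is small.}
Without the drift, \eqref{E.SDE} generates a flow of invertible real-affine maps $y\mapsto M_ty+B_t$. Writing $z=M_ty+B_t$, we get the random ODE
\[
\dot y=M_t^{-1}\big(\,\overline{M_ty+B_t}\,\big)^2 .
\]
Let $\mathcal A$ be the event that $|M_t-I|+|B_t|\le\delta$ on $[0,3]$. It has probability $p_1>0$, by the support theorem. If $\delta$ is a small absolute constant, then $|\dot y-\bar y^2|\le\frac14(1+|y|^2)$ on~$\mathcal A$. Hence $R:=\Re y^3$ satisfies $\dot R\ge\frac94|y|^4-\frac34|y|^2$, and in particular
\begin{equation}\label{E.R}
\dot R\ge|y|^4-1\quad\text{for all }y,\qquad\dot R\ge\tfrac32|R|^{4/3}\quad\text{if }|R|\ge1 .
\end{equation}

By the second inequality, if $R(t_0)\ge27$ for some $t_0\le2$, the solution explodes by time $t_0+\frac23$. The same inequality, used backward in time, rules out $R(t_0)\le-27$ for $t_0\in[1,3]$. So if $\tau>3$, then $|R|<27$ on $[1,2]$, and the first inequality gives $\int_1^2|y|^4\,dt\le55$. Thus $|y|<3$, and hence $|z|\le4$, at some time in $[1,2]$. We have shown that, on $\mathcal A$:
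\begin{enumerate}
\item[(a)] any solution that starts in $O:=\{\Re z^3>27\}$ explodes by time~$1$;
\item[(b)] every solution either explodes or visits the disc $D:=\{|z|\le4\}$ by time~$3$.
\end{enumerate}

\medskip\noindent\emph{Step 2: Good points.}
Call a point \emph{good} if some control steers it into~$O$. The set of good points is open, and it contains $\C\setminus\Rcal$ by Lemma~\ref{L.det}. With a large control acting for a short time, one can follow the orbit of the field $Z_k(z):=b_k+\bar c_k\bar z$ as closely as one wishes, in either direction. A point is therefore good if its orbit under some $Z_k$ leaves~$\Rcal$.

The probability of entering the open set $O$ before a given time is lower semicontinuous in the starting point. Together with the support theorem, (a) and the strong Markov property, this shows that for each compact set $G$ of good points there are $t_G,p_G>0$ such that
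\begin{equation}\label{E.good}
\Pb_z(\tau\le t_G)\ge p_G\qquad\text{for all }z\in G .
\end{equation}

\medskip\noindent\emph{Step 3: The case where some $b_k$ is nonzero.}
At least one of $\pm b_k$ lies outside the closed cone~$\Rcal$, so the orbit of $Z_k$ through the origin leaves~$\Rcal$. Hence a neighborhood of the origin consists of good points. The drift carries every point of $\Rcal$ into that neighborhood, so all points are good. By (b) and~\eqref{E.good} with $G=D$,
\[
\Pb_z(\tau\le3+t_D)\ge p_1p_D\qquad\text{for all }z\in\C .
\]
Iterating this bound with the Markov property gives the exponential tail.

\medskip\noindent\emph{Step 4: The case where all the $b_k$ vanish.}
If the $c_k$ vanish too, Lemma~\ref{L.det} applies. So let $\gamma:=\sum_k|c_k|^2>0$, and note that a solution that starts away from the origin never reaches it. We claim that, almost surely on $\{\tau=\infty\}$, the path $z_t$ has a limit point as $t\to\infty$ that is neither zero nor good.

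First, $z_t$ does not converge to zero. Write $z=re^{i\varphi}$ and $\psi_k:=2\varphi+\arg c_k$, and regard $Z_k$ as a first order operator. Then $Z_k\log r=|c_k|\cos\psi_k$ and $Z_k\psi_k=-2|c_k|\sin\psi_k$, so
\[
Z_k^2\log r=2|c_k|^2\sin^2\psi_k\ge0,\qquad Z_k^2\,r=|c_k|^2r\,(1+\sin^2\psi_k)\ge|c_k|^2r .
\]
The generator $\mathcal L$ is the sum of the drift and $\frac12\sum_kZ_k^2$. For $F:=\log r+4r/\gamma$ and $0<r\le\gamma/4$, we get
\[
\mathcal LF\ge-r+\frac4\gamma\Big(\frac\gamma2r-r^2\Big)\ge0 .
\]
Start at any integer time at which $|z_t|<\gamma/4$, and stop when $|z_t|=\gamma/4$. Then $F(z_t)$ is a local submartingale bounded from above, so it has a finite limit almost surely. This excludes $z_t\to0$.

Second, the analogs of $\mathcal A$ on the intervals $[3n,3n+3]$ are independent and have probability~$p_1$, so infinitely many of them occur. By (b), $z_t$ visits $D$ at arbitrarily large times. As the path is continuous and does not tend to zero, it has a limit point in $D\setminus\{0\}$.

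Third, L\'evy's zero--one law shows that $\Pb_{z_t}(\tau<\infty)\to0$ almost surely on $\{\tau=\infty\}$. By~\eqref{E.good}, no limit point is good. This proves the claim.

It remains to locate the points that are not good. The field $Z_k$ is transverse to the ray $\{-s\zeta^j:s>0\}$ unless $\bar c_k\zeta^j$ is real. If each of the three rays is transverse to some $Z_k$, all nonzero points are good, and the claim gives $\tau<\infty$ almost surely.

Otherwise, after replacing $z$ by $\zeta^{-j}z$ for a suitable $j$, we may assume that all the $c_k$ are real. The two non-real rays are then transverse to any nonzero $Z_k$, so the limit point in the claim is a negative real number. With $z=x+iy$, the equation becomes
\[
dx=(x^2-y^2)\,dt+x\sum_kc_k\circ dW^k,\qquad dy=-2xy\,dt-y\sum_kc_k\circ dW^k .
\]
Since $\Im z^3\ne0$ initially, $y$ never vanishes, and by symmetry we may take $y>0$. The noise cancels in the product:
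\[
d(xy)=-y\,(x^2+y^2)\,dt .
\]
If the path has a negative real limit point, then $xy<0$ at some time. As $xy$ decreases, it stays away from zero from then on. But $xy$ tends to zero along any sequence that converges to that limit point. This contradiction shows that $\tau<\infty$ almost surely.
\end{proof}

\end{appendices}

\end{document}
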